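\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\ch}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{Im}}
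\newcommand{\reg}{\mathrm{reg}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\Dc}{D_{\mathrm{cris}}}

\begin{document}
\title[Surfaces over $\Q_p$ without torsion zero-cycles]{Surfaces of every degree over $\Q_p$\\ without torsion zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge 5$. For every sufficiently large prime $p$, we show that there are smooth surfaces $X\subset\P^3$ of degree $d$ over $\Q_p$, definable over $\Q$, whose Chow group of zero-cycles is torsion-free. For these surfaces the $p$-adic regulator on $\ch^2(X,1)$ maps onto the Bloch--Kato group $H^1_g$. To our knowledge, they are the first surfaces of geometric genus at least two over a $p$-adic field for which the torsion is known to be finite.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective surface over a field $k$, and let $\ch_0(X)$ be its group of zero-cycles modulo rational equivalence. If $k$ is algebraically closed, Roitman's theorem describes the torsion of $\ch_0(X)$ in terms of the Albanese variety. Over arithmetic fields, the torsion depends on the supply of elements in the higher Chow group $\ch^2(X,1)$, and even its finiteness is hard to decide.

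We consider the case of a $p$-adic field $k$. The torsion is finite if the geometric genus $p_g$ is zero (\cite{CTR}, \cite{Sal}). It can be infinite for surfaces of degree at least $5$ in $\P^3$. This was discovered by Asakura and Saito \cite{ASaito} for the $\ell$-primary part with $\ell\ne p$, and Asakura \cite{As} found a quintic with infinite $p$-primary torsion. These surfaces have transcendental moduli, and Asakura and Sato \cite[Introduction]{ASato} asked whether finiteness holds for varieties that come from a number field. The main difficulty is the $p$-primary part. By Saito and Sato \cite{SS}, its finiteness is reduced to showing that the $p$-adic regulator
\begin{equation}\label{regintro}
\reg\colon \ch^2(X,1)\otimes\Q_p\longrightarrow H^1(k,H^2(\overline X,\Q_p(2)))
\end{equation}
has image $H^1_g$. Asakura and Sato did this for an elliptic $K3$ surface over $\Q_p$, and so obtained the first surface with $p_g>0$ and finite torsion. As far as we know, it has remained open whether the torsion is finite for even one surface of degree at least $5$, or for any surface with $p_g\ge2$.

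We solve this existence problem in every degree. The surfaces we use are
\begin{equation}\label{surface}
X_a\colon\quad \alpha_1\alpha_2\cdots\alpha_d=\beta_1\beta_2\cdots\beta_d ,
\end{equation}
where $\alpha_i,\beta_j$ are linear forms on $\P^3$ and $a$ is the vector of their $8d$ coefficients. Let $\mu$ be the Haar measure on $\Z_p^{8d}$ of total mass one.

\begin{thm}[Theorem \ref{mainthm}]\label{mainintro}
Fix $d\ge5$. For all sufficiently large primes $p$ there are open subsets $\Omega_p\subset\Z_p^{8d}$ with
$$\liminf_{p\to\infty}\mu(\Omega_p)\ge\frac12$$
such that for every $a\in\Omega_p$ the surface $X=X_a$ over $\Q_p$ is smooth and has the following properties.
\begin{enumerate}
\item The group $\ch_0(X)$ is torsion-free.
\item The image of \eqref{regintro} is $H^1_g(\Q_p,H^2(\overline X,\Q_p(2)))$.
\end{enumerate}
\end{thm}

These surfaces are of general type, with $p_g=\binom{d-1}{3}$. Since $\Omega_p$ is open, it contains a positive proportion of the vectors in $\Z^{8d}$. Thus the question of Asakura and Sato has a positive answer at $p$ for a positive proportion of the surfaces \eqref{surface} over $\Q$.

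The proof uses the union $D$ of the $d^2$ lines $\alpha_i=\beta_j=0$. Every loop in $D$ carries a higher Chow cycle. The part of $H^1_g$ that these cycles must span has dimension about $5d^3/6$, and $D$ has about $d^3$ independent loops. We do not evaluate the individual regulators. Instead, we show that they span as soon as
\begin{equation}\label{transintro}
F^2H^2_{\dR}(X\setminus D)+H^2_{\dR}(X\setminus D)^{\varphi=p^2}=H^2_{\dR}(X\setminus D),
\end{equation}
where $F$ is the Hodge filtration and $\varphi$ is the crystalline Frobenius. On a residue disc of the parameter space, the second summand is horizontal and the first one moves. So \eqref{transintro} holds almost everywhere if the monodromy group of $H^2(X\setminus D)$ has a large unipotent radical. We obtain such a radical by computing the span of the vanishing cycles of the function $\prod\alpha_i/\prod\beta_j$. The monodromy group also shows that asymptotically at least half of the special fibers acquire no new divisor classes.

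We now indicate what is taken from earlier work. Sasaki \cite{Sas} studied the surfaces \eqref{surface} and cycles on their lines over $\C$, and proved surjectivity of the real regulator for $d=4$. See also \cite{MSS} for cycles supported on a normal crossing divisor. The passage from regulators to torsion through syntomic cohomology goes back to Langer and Saito \cite{LS}. Asakura and Sato \cite{ASato} bound the rank of a regulator from below by bounding the Galois invariants of an open surface from above, and we do the same. Their upper bound comes from formal Eisenstein series on an elliptic surface. Ours comes from monodromy, through the comparison of complex and $p$-adic period maps of Lawrence and Venkatesh \cite{LV}.

The question of Asakura and Sato for an arbitrary surface over a number field remains open. Our argument is also specific to the base field $\Q_p$ (see Remark \ref{limits}).

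\subsection{Outline of the paper}
Section \ref{prelim} contains a criterion for $\ch_0(X)$ to be torsion-free. Sections \ref{family} and \ref{cycles} introduce the surfaces and the cycles. In Section \ref{regulator}, we reduce the computation of the regulator to a statement about complex monodromy, which is proved in Section \ref{monodromy}. In Section \ref{main}, we count the suitable special fibers and deduce Theorem \ref{mainintro}.

\subsection{Notations}
The integer $d\ge5$ is fixed, and $p\ge5$ is a prime. A bar denotes base change to an algebraic closure. We write $H^i(\Q_p,-)$ for continuous Galois cohomology, and $b_2$ for the second Betti number. For an abelian group $N$, the subgroups of $m$-torsion and of $\ell$-primary torsion are $N[m]$ and $N\{\ell\}$.

\section{Preliminaries}\label{prelim}
Throughout this section, $\cX\subset\P^3_{\Z_p}$ is a hypersurface smooth over $\Z_p$, with generic fiber $X$ and special fiber $Y$.

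\subsection{The $p$-adic regulator map}
Elements of $\ch^2(X,1)$ are given by finite sums $\sum(C_j,g_j)$, taken modulo tame symbols. Here $g_j$ is a non-zero rational function on a curve $C_j\subset X$, and $\sum\operatorname{div}(g_j)=0$. Since $H^3(\overline X,\Z_p)=0$, the \'etale cycle map and the Hochschild--Serre spectral sequence give a homomorphism
\begin{equation}\label{integralreg}
\ch^2(X,1)\longrightarrow H^1(\Q_p,H^2(\overline X,\Z_p(2))).
\end{equation}
Its $\Q_p$-linear extension is the map $\reg$ of \eqref{regintro}. For a constant $c\in\Q_p^\times$, the regulator of $(C,c)$ is, up to sign, the product of the class of $C$ and the Kummer class of $c$. The Kummer classes span the two-dimensional space $H^1(\Q_p,\Q_p(1))=H^1_g(\Q_p,\Q_p(1))$.

Let $N$ be a crystalline representation. The subspace $H^1_f(\Q_p,N)$ consists of the classes of crystalline extensions. We use the following formulas from \cite[Section 3]{BK}:
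\begin{equation}\label{BKformulas}
\begin{aligned}
H^0(\Q_p,N)&=F^0\Dc(N)\cap\Dc(N)^{\varphi=1},\\
\dim H^1_f(\Q_p,N)&=\dim\Dc(N)/F^0+\dim H^0(\Q_p,N),\\
\dim H^1_g(\Q_p,N)&=\dim H^1_f(\Q_p,N)+\dim\Dc(N^\vee(1))^{\varphi=1}.
\end{aligned}
\end{equation}
The representation $H^2(\overline X,\Q_p)$ is crystalline, and its filtered $\varphi$-module is $H^2_{\dR}(X)$. By \cite{KM}, the characteristic polynomial of $\varphi$ is that of the geometric Frobenius on $H^2(\overline Y,\Q_\ell)$ for any $\ell\ne p$. All its roots have complex absolute value $p$.

\subsection{A criterion for the absence of torsion}
Let $\Z(2)$ be Bloch's cycle complex on $\cX$. We need the following known results.

\begin{prop}[{\cite{Le}, \cite[Theorems 1.2 and 1.3]{Ge}, \cite{Ku}}]\label{known}\
\begin{enumerate}
\item There is an exact localization sequence
$$\ch^2(\cX,1)\to\ch^2(X,1)\to\Pic(Y)\to\ch^2(\cX)\to\ch_0(X)\to0.$$
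\item For every $m\ge1$, there is an exact sequence
$$0\to\ch^2(\cX,1)/m\to H^3_{\mathrm{Zar}}(\cX,\Z/m(2))\to\ch^2(\cX)[m]\to0,$$
and its middle term injects into $H^3_{\et}(\cX,\Z/m(2))$.
\item In the \'etale topology, $\Z/m(2)\simeq\mu_m^{\otimes2}$ wherever $m$ is invertible. The restriction of $\Z/p^n(2)$ to $Y$ is the syntomic complex $\mathscr S_n(2)$, compatibly with change of $n$.
\end{enumerate}
\end{prop}

The next proposition is a variant of the finiteness criteria of \cite{LS}, \cite{SS} and \cite{ASato}. The conclusion is stronger because the cohomology of a hypersurface is torsion-free.

\begin{prop}\label{criterion}
Suppose that $\Pic(X)$ and $\Pic(Y)$ have the same rank $\rho$, and that
\begin{equation}\label{rankhyp}
\dim\im(\reg)\ge\rho+b_2-p_g.
\end{equation}
Then $\ch_0(X)$ is torsion-free, and \eqref{rankhyp} is an equality.
\end{prop}

\begin{proof}
The boundary of $(C,p)$ in $\Pic(Y)$ is the specialization of $C$, up to sign. Specialization preserves intersection numbers, so it is injective on $\Pic(X)\otimes\Q$. By the first hypothesis, $\ch^2(X,1)\to\Pic(Y)$ has finite cokernel. Hence the surjection $\ch^2(\cX)\to\ch_0(X)$ has finite kernel, and it suffices to show that $\ch^2(\cX)\{\ell\}=0$ for every prime $\ell$. By Proposition \ref{known} (ii), this follows if the injection
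\begin{equation}\label{injection}
\ch^2(\cX,1)\otimes\Q_\ell/\Z_\ell\hookrightarrow H^3_{\et}(\cX,\Q_\ell/\Z_\ell(2))
\end{equation}
is onto.

Let $\ell\ne p$. By proper base change, the target of \eqref{injection} is the group of Frobenius coinvariants of $H^2(\overline Y,\Z_\ell(2))\otimes\Q_\ell/\Z_\ell$. It is zero, since $1$ is not an eigenvalue of Frobenius on $H^2(\overline Y,\Q_\ell(2))$.

Let $\ell=p$, and put $\cX_n=\cX\otimes\Z/p^n$. Proper base change gives $H^3_{\et}(\cX,\Z/p^n(2))=H^3(Y,\mathscr S_n(2))$. By the definition of the syntomic complex, there is an exact sequence
$$H^0(\cX_n,\Omega^2)\xrightarrow{1-\varphi/p^2}H^2_{\dR}(\cX_n)\to H^3(Y,\mathscr S_n(2))\to H^1(\cX_n,\Omega^2)=0.$$
The Hodge and de Rham cohomology groups of $\cX/\Z_p$ are free and commute with base change. So the target of \eqref{injection} is $N\otimes\Q_p/\Z_p$, where
$$N=\operatorname{Coker}\bigl(1-\varphi/p^2\colon H^0(\cX,\Omega^2)\to H^2_{\dR}(\cX)\bigr).$$
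As $p^2$ is not an eigenvalue of $\varphi$, the rank of $N$ is $s=b_2-p_g$. Thus the target of \eqref{injection} is isomorphic to $(\Q_p/\Z_p)^s$.

Let $I$ be the $\Z_p$-span of the image of $\ch^2(\cX,1)$ under $\reg$. It is free of finite rank by \eqref{integralreg}. The localization sequence gives
$$\rk I\ge\dim\im(\reg)-\rho\ge s.$$
The source of \eqref{injection} is therefore a subgroup of $(\Q_p/\Z_p)^s$ that surjects onto $I\otimes\Q_p/\Z_p$, a divisible group of corank at least $s$. By Pontryagin duality, the subgroup is the whole group and $\rk I=s$. This proves both assertions.
\end{proof}

\section{The family of surfaces}\label{family}
We regard $a=(\alpha_1,\dots,\alpha_d,\beta_1,\dots,\beta_d)$ as a point of $\A^{8d}_\Z$, and put $A=\prod\alpha_i$ and $B=\prod\beta_j$. Let $S\subset\A^{8d}_\Z$ be the open set where any four of the $2d$ forms are linearly independent. In $\P^3\times S$, define
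$$\cX=\{A=B\},\qquad L_{ij}=\{\alpha_i=\beta_j=0\},\qquad\cD=\bigcup_{i,j}L_{ij}.$$
The fibers over $a$ are $X_a$ and $D_a$, and $U_a=X_a\setminus D_a$. We omit $a$ when it is fixed.

\begin{lem}\label{snc}
The morphism $\cX\to S$ is smooth along $\cD$, and $\cD$ is a relative simple normal crossing divisor.
\end{lem}

\begin{proof}
At a point of $\cD$, at least one $\alpha_i$ and one $\beta_j$ vanish. At most three forms vanish in all, and they are part of a system of relative local coordinates on $\P^3\times S$. After exchanging $A$ and $B$ if necessary, the local equation of $\cX$ is $y=ux$ or $y=uxx'$ with $u$ a unit. In both cases $\cX$ is smooth over $S$, and $\cD$ is given on it by $x=0$ or $xx'=0$.
\end{proof}

Let $T\subset S$ be the open set over which $\cX$ is smooth. By Lemma \ref{snc} and Bertini's theorem for the pencil $A=tB$, the scheme $T_\Q$ is non-empty.

Let $a$ be a point of $T$. In the rest of this section, cohomology may be Betti, $\ell$-adic, or (in characteristic zero) de Rham cohomology. Let $\Lambda\subset H^2(X)$ be the span of the lines $L_{ij}$, and let $V$ be its orthogonal complement.

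\begin{lem}\label{ranks}
We have $H^2(X)=\Lambda\oplus V$, with
$$\rho:=\dim\Lambda=(d-1)^2+1,\qquad b:=\dim V=(d-1)(d-2)^2.$$
\end{lem}

\begin{proof}
Two distinct lines $L_{ij}$ and $L_{i'j'}$ meet exactly when $i=i'$ or $j=j'$, and $L_{ij}^2=2-d$. So the intersection matrix is $J\otimes1+1\otimes J-d$, where $J$ is the $d\times d$ matrix with all entries $1$. Its eigenvalues are $d$, $-d$ and $0$, with multiplicities $1$, $(d-1)^2$ and $2d-2$. Its kernel is spanned by differences of the plane sections $\sum_jL_{ij}$ and $\sum_iL_{ij}$, and these differences are zero in cohomology. Hence $\Lambda$ is non-degenerate of dimension $\rho$. The value of $b$ follows from $b_2=d^3-4d^2+6d-2$.
\end{proof}

The dual graph $\Gamma$ of $D$ is connected, with $d^2$ vertices and $d^2(d-1)$ edges. Its first Betti number is
$$w=d^3-2d^2+1.$$
We write an element of $H_1(\Gamma,\Z)$ as a family of integers $(n_{L,P})$, indexed by the pairs of a line $L\subset D$ and a node $P\in L$ of $D$, such that
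\begin{equation}\label{flow}
\sum_{P\in L}n_{L,P}=0\ \text{ for each }L,\qquad\sum_{L\ni P}n_{L,P}=0\ \text{ for each }P.
\end{equation}
Let $L^\circ$ be $L$ with the nodes removed. By purity, $W:=H^3_D(X)$ is the kernel of the sum of the residue maps $\bigoplus_LH^1(L^\circ)(-1)\to\bigoplus_PH^0(P)(-2)$. Thus $W=H_1(\Gamma)(-2)$. Since $H^3(X)=0$, we obtain an exact sequence
\begin{equation}\label{extension}
0\longrightarrow V\longrightarrow H^2(U)\longrightarrow W\longrightarrow0.
\end{equation}
Over $\C$ this is a sequence of mixed Hodge structures, with $V$ pure of weight $2$ and $W$ of type $(2,2)$. In particular, $F^2H^2(U)$ maps onto $W$ and has dimension $p_g+w$.

\section{Construction of higher Chow cycles}\label{cycles}
Let $a\in T(\Z_p)$, and let $X$ be the corresponding surface over $\Q_p$. All lines and nodes of $D$ are defined over $\Q_p$.

\begin{dfn}
Let $\gamma=(n_{L,P})\in H_1(\Gamma,\Z)$. On each line $L$, choose $g_L\in\Q_p(L)^\times$ with divisor $\sum_Pn_{L,P}P$. We put
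$$\xi_\gamma=\sum_L(L,g_L)\in\ch^2(X,1).$$
\end{dfn}

The first condition in \eqref{flow} shows that $g_L$ exists, and the second shows that $\xi_\gamma$ is a cycle. For example, a triangle in the plane $\beta_1=0$ gives
$$(L_{11},\alpha_2/\alpha_3)+(L_{21},\alpha_3/\alpha_1)+(L_{31},\alpha_1/\alpha_2).$$

Consider \eqref{extension} in $p$-adic \'etale cohomology. The Galois action on $W(2)=H_1(\Gamma,\Q_p)$ is trivial, so there is a connecting map
$$\partial\colon H_1(\Gamma,\Q_p)\longrightarrow H^1(\Q_p,V(2)).$$

\begin{prop}\label{image}
The image of $\reg$ contains $H^1(\Q_p,\Lambda(2))\oplus\im(\partial)$. The first summand has dimension $2\rho$.
\end{prop}

\begin{proof}
We have $\Lambda(2)\simeq\Q_p(1)^\rho$, and the regulators of the cycles $(L_{ij},c)$ with $c\in\Q_p^\times$ span $H^1(\Q_p,\Lambda(2))$.

The cycle $\xi_\gamma$ has a class in $H^3_D(X,\Q_p(2))$, which restricts on $L^\circ$ to the Kummer class of $g_L$. The image of this class in $W(2)$ is therefore $\pm\gamma$. By the description of Abel--Jacobi maps as extension classes \cite[Section 9]{Ja}, the component of $\reg(\xi_\gamma)$ in $H^1(\Q_p,V(2))$ is $\pm\partial\gamma$.
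\end{proof}

\section{Computation of the regulator}\label{regulator}
Let $\cH$ be the second relative de Rham cohomology of $\cX$ over $T$ with logarithmic poles along $\cD$. It carries the Gauss--Manin connection. After finitely many primes are inverted, $\cH$ is a vector bundle, $F^2\cH$ is a subbundle, and both commute with base change. From now on, $p$ is not one of these primes.

\subsection{The Frobenius splitting}
For $a\in T(\Z_p)$, put $H_a=\cH_a\otimes\Q_p=H^2_{\dR}(U_a/\Q_p)$. We use two standard facts about a smooth proper scheme with a relative normal crossing divisor.
\begin{itemize}
\item[(C1)] If $y\in T(\F_p)$ is the reduction of $a$, then $H_a$ is the rational logarithmic crystalline cohomology of $(X_y,D_y)$. So it has a Frobenius $\varphi$, compatible with that of $H^2_{\dR}(X_a)$. If $a'$ also reduces to $y$, the resulting isomorphism $H_a\simeq H_{a'}$ is parallel transport for the Gauss--Manin connection \cite[Section 6]{Ka}.
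\item[(C2)] The representation $H^2(\overline U_a,\Q_p)$ is crystalline, and its filtered $\varphi$-module is $H_a$ \cite[Theorem 5.3]{Fa}.
\end{itemize}
Put $W_a=H_a^{\varphi=p^2}$. The eigenvalues of $\varphi$ on $V$ have absolute value $p$. By (C2) and \eqref{extension}, $\varphi$ acts on $H_a/V$ as the scalar $p^2$. Hence
\begin{equation}\label{splitting}
H_a=V\oplus W_a,\qquad\dim W_a=w.
\end{equation}

\begin{dfn}
A point $a\in T(\Z_p)$ is \emph{transversal} if $F^2H_a+W_a=H_a$.
\end{dfn}

\begin{prop}\label{transrank}
If $a$ is transversal, then $\im(\partial)=H^1_f(\Q_p,V(2))$, and this space has dimension $b-p_g$.
\end{prop}

\begin{proof}
Since $p^2$ is not an eigenvalue of $\varphi$ on $V$, the formulas \eqref{BKformulas} give $H^0(\Q_p,V(2))=0$ and $\dim H^1_f(\Q_p,V(2))=b-p_g$. By (C2), the image of $\partial$ lies in $H^1_f$, and
$$\operatorname{Ker}(\partial)\simeq H^0(\Q_p,H^2(\overline U_a,\Q_p(2)))\simeq F^2H_a\cap W_a.$$
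By transversality, the last space has dimension $(p_g+w)+w-(b+w)=w-(b-p_g)$. So $\partial$ has rank $b-p_g$.
\end{proof}

\subsection{Variation on a residue disc}
For a base point $a\in T(\C)$, let $\Pi=\pi_1(T(\C),a)$ act on $H=H^2(U_a,\C)$. The following theorem is proved in Section \ref{monodromy}.

\begin{thm}\label{moving}
For every base point $a$ and every subspace $W'\subset H$ with $H=V\oplus W'$, there is $g\in\Pi$ such that $g(F^2H)+W'=H$.
\end{thm}

We transfer it to the $p$-adic setting by the method of \cite[Section 3]{LV}.

\begin{prop}\label{almostall}
The transversal points form an open subset of $T(\Z_p)$ whose complement has measure zero.
\end{prop}

\begin{proof}
Fix $y\in T(\F_p)$ and a lift $a_0\in\Z^{8d}$. The residue disc of $y$ consists of the points $a_0+z$ with $z\in(p\Z_p)^{8d}$. Choose a basis of $\cH$ over the local ring of $T$ at $y$ that extends a basis of $F^2\cH$. In this basis, formal parallel transport from $a_0+z$ to $a_0$ is a matrix $\tau(z)$ with entries in $\Q[[z]]$. The coefficient of $z^n$ has entries in $\frac1{n!}\Z_{(p)}$, for every multi-index $n$. Thus $\tau(z)$ converges on $(p\Z_p)^{8d}$. It also converges for small complex $z$.

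By (C1), $\tau(z)$ carries $W_{a_0+z}$ to $W_{a_0}$. Form the matrix whose columns are the images under $\tau(z)$ of the basis of $F^2\cH$, followed by a basis of $W_{a_0}$. The point $a_0+z$ is transversal exactly when some minor of size $b+w$ does not vanish at $z$. These minors are power series in $\Q_p[[z]]$ that converge on $(p\Z_p)^{8d}$. The zero set of a non-zero series of this kind is closed and has measure zero. So it suffices to show that some minor is a non-zero series.

Suppose that all the minors are zero. Choose a field embedding $\Q_p\hookrightarrow\C$, and let $W'\subset H^2(U_{a_0},\C)$ be the scalar extension of $W_{a_0}$. It is a complement of $V$ by \eqref{splitting}. The embedding fixes the coefficients of $\tau(z)$. Hence, for all small complex $z$, the parallel transport of $F^2\cH_{a_0+z}$ and $W'$ fail to span $H^2(U_{a_0},\C)$. By analytic continuation, the same holds at every point of the universal cover of $T(\C)$. At the points above $a_0$, this contradicts Theorem \ref{moving}.
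\end{proof}

\section{The monodromy action}\label{monodromy}
In this section all varieties are over $\C$, and (co)homology has rational coefficients unless stated otherwise.

\subsection{The discriminant}
For $a\in S$, put
$$M_a=\P^3\setminus\{AB=0\},\qquad f_a=A/B\colon M_a\to\C^\times.$$
For $t\in\C^\times$, let $a_t$ be obtained from $a$ by replacing $\beta_1$ with $t\beta_1$. Then $U_{a_t}=f_a^{-1}(t)$. By Lemma \ref{snc}, the singular points of $X_a$ are the critical points of $f_a$ with value $1$. Let $\Sigma=S\setminus T$.

\begin{lem}\label{discriminant}
The set $\Sigma$ is irreducible. Moreover, there is $a\in T$ with the following properties.
\begin{enumerate}
\item The critical points of $f_a$ are non-degenerate, and their critical values are distinct.
\item The curve $t\mapsto a_t$ meets $\Sigma$ transversally, at points where $\Sigma$ is a smooth hypersurface.
\end{enumerate}
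\end{lem}

\begin{proof}
Let $C$ be the scheme of pairs $(a,x)$ with $a\in S$, $x\in M_a$ and $d\log f_a(x)=0$. On an affine chart of $\P^3$, represent $x$ by a vector. Write $\alpha_i=s_i\alpha_i'$ and $\beta_j=t_j\beta_j'$ with $\alpha'_i(x)=\beta'_j(x)=1$. Then
$$d\log f_a(x)=\sum_i\alpha'_i-\sum_j\beta'_j,\qquad f_a(x)=\prod_is_i\Big/\prod_jt_j.$$
So $C$ is open in a locally trivial bundle over $\P^3$ with fiber $\A^{6d-3}\times\mathbb G_m^{2d}$. It is non-empty, because any four of the normalized forms can be chosen freely. Thus $C$ is smooth and irreducible of dimension $8d$. The locus $f_a(x)=1$ in $C$ has the same description with $\mathbb G_m^{2d-1}$ in place of $\mathbb G_m^{2d}$. It is irreducible, and so is its image $\Sigma$.

The projection $C\to S$ is finite \'etale over a dense open set. There the critical points are non-degenerate, and locally they are holomorphic functions $x_1(a),\dots,x_r(a)$. Put $c_k(a)=f_a(x_k(a))$. As $x_k$ is critical, the derivative of $\log c_k$ along a variation $\dot\alpha_1$ of $\alpha_1$ is $\dot\alpha_1(x_k)/\alpha_1(x_k)$. This linear functional determines $x_k$, so the functions $c_k$ are pairwise distinct. Choose $a$ at which their values are distinct, and rescale $\beta_1$ so that no value is $1$. Then $a\in T$ and (i) holds.

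For $t_0=c_k(a)$, the surface $X_{a_{t_0}}$ has a single singular point. Near $a_{t_0}$, the set $\Sigma$ is therefore defined by setting the corresponding critical value equal to $1$. Along the curve, this critical value is $t_0/t$, which has non-zero derivative. This proves (ii).
\end{proof}

\subsection{The span of the vanishing cycles}
Take $a$ as in Lemma \ref{discriminant} as the base point. By Poincar\'e duality on $X$, the dual of \eqref{extension} is
\begin{equation}\label{dualextension}
0\longrightarrow W^\vee\longrightarrow H_2(U)\longrightarrow V\longrightarrow0.
\end{equation}
The group $\Pi$ acts trivially on $W^\vee$, since each line and each node is defined over $T$. A path in $\C^\times$ from $1$ to a critical value of $f_a$, avoiding critical values on the way, determines a vanishing cycle $\delta\in H_2(U)$. The corresponding loop acts on $H_2(U)$ by the Picard--Lefschetz formula
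$$s_\delta(v)=v+(v\cdot\delta)\delta,\qquad\delta\cdot\delta=-2.$$
Let $E\subset H_2(U)$ be the span of all these vanishing cycles.

\begin{prop}\label{span}
The space $E$ maps onto $V$, and $\dim E=b+(d-1)^2(d-2)$.
\end{prop}

\begin{proof}
Put $M=M_a$ and $\widetilde M=\{(x,s)\in M\times\C\mid f_a(x)=e^s\}$. The fiber of $\widetilde M\to\C$ over $0$ is $U$. By Lemma \ref{snc}, this map extends to a proper family by adding a relative normal crossing divisor along which the family is smooth. So Lefschetz theory applies as in the proper case. Up to homotopy, the preimage of a large disc is obtained from $U$ by attaching $3$-cells along vanishing cycles. Passing to the limit over the discs gives an exact sequence
$$0\longrightarrow E\longrightarrow H_2(U)\longrightarrow H_2(\widetilde M)\longrightarrow0.$$

The space $M$ is the complement of $2d-1$ affine planes in general position in $\C^3$. By Hattori's theorem \cite{Ha}, it has the homotopy type of the $3$-skeleton of $(S^1)^{2d-1}$. Hence $\pi_1(M)=\Z^{2d-1}$ and $\pi_2(M)=0$. The map $\pi_1(M)\to\pi_1(\C^\times)$ is onto, since $f_a$ has a simple zero along $\alpha_1=0$. So $\widetilde M$ is connected, with $\pi_1(\widetilde M)=\Z^{2d-2}$ and $\pi_2(\widetilde M)=0$. It follows that $H^2(\widetilde M)=\bigwedge^2H^1(\widetilde M)$, and
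$$\dim E=b+w-\binom{2d-2}{2}=b+(d-1)^2(d-2).$$

The annihilator $E^\perp\subset H^2(U)$ is the image of $H^2(\widetilde M)$. Since $H^1(M)\to H^1(\widetilde M)$ is onto, $E^\perp\otimes\C$ is spanned by classes $d\log u\wedge d\log u'$, where $u$ and $u'$ are ratios of the linear forms. Thus the rational subspace $E^\perp$ lies in $F^2$. As $V$ is pure of weight $2$, we get $E^\perp\cap V=0$. Dually, $E$ maps onto $V$.
\end{proof}

\subsection{The algebraic monodromy group}
We use a lemma of Deligne \cite[Section 4.4]{De}. Let $G$ be an algebraic subgroup of the orthogonal group of a non-degenerate complex quadratic space. Suppose that $G$ is generated, as an algebraic group, by the reflections in the vectors of a single $G$-orbit, and that this orbit spans the space. Then $G$ is either finite or the full orthogonal group.

\begin{prop}\label{orthogonal}
The image of $\Pi$ is Zariski dense in $\mathrm O(V)$.
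\end{prop}

\begin{proof}
The complement of $T$ in $\C^{8d}$ is the union of the closure of $\Sigma$ and the divisors on which four given forms are dependent. The group $\Pi$ is generated by meridians of these hypersurfaces. We first show that meridians of the second kind act trivially on $V$.

At a general point of such a divisor, the four given forms vanish at one point $x_0\in\P^3$, and all other quadruples are independent. The divisor is stable under rescaling $\beta_1$. So Bertini's theorem and the proof of Lemma \ref{snc} show that the surface is smooth outside $x_0$. If the four forms all divide $A$, or all divide $B$, then $x_0$ is not on the surface. If exactly one or exactly three of them divide $A$, then the surface is smooth at $x_0$. In these cases the meridian acts trivially.

In the remaining case we may assume that the forms are $\alpha_1,\alpha_2,\beta_1,\beta_2$. The tangent cone at $x_0$ is a general member of the pencil of conics spanned by $\alpha_1\alpha_2$ and $\beta_1\beta_2$, so $x_0$ is a node. Take a disc $\Delta$ transversal to the divisor, with parameter $s$. The four forms are local coordinates on $\P^3\times\Delta$ at $(x_0,0)$. Hence the total space of the family has an ordinary double point there. By the Morse lemma with a parameter, the family is locally $z_1^2+z_2^2+z_3^2=c(s)$, and $c$ must vanish to order exactly two. The monodromy is the square of a reflection, so it is trivial.

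All meridians of the irreducible hypersurface $\Sigma$ are conjugate. Therefore the image of $\Pi$ in $\mathrm O(V)$ is generated by the reflections in one orbit of vectors. By Lemma \ref{discriminant}, this orbit contains the images of all the vanishing cycles above. It spans $V$ by Proposition \ref{span}. By Deligne's lemma, it remains to exclude a finite image.

A non-zero invariant subspace of $V\otimes\R$ contains a vector $v$ with $v\cdot\delta\ne0$ for some $\delta$ in the orbit. It then contains $\delta$, and hence the whole orbit. So $V\otimes\R$ is irreducible. On an irreducible real representation of a finite group, every non-zero invariant symmetric form is definite. But $V\otimes\R$ has negative vectors $\delta$, and it has positive vectors since $p_g>0$.
\end{proof}

Let $G$ be the Zariski closure of the image of $\Pi$ in $\mathrm{GL}(H_2(U,\C))$. We use complex coefficients for the rest of this section. By \eqref{dualextension}, the kernel $G_u$ of the surjection $G\to\mathrm O(V)$ is a closed subgroup of the vector group $\Hom(V,W^\vee)$.

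\begin{prop}\label{unipotent}
We have $G_u=\Hom(V,R)$ for a subspace $R\subset W^\vee$ with
$$\dim R\ge(d-1)^2(d-2)>b.$$
\end{prop}

\begin{proof}
The group $G_u$ is a linear subspace of $V^\vee\otimes W^\vee$, and it is stable under $\mathrm O(V)$ by conjugation. Since $V$ is irreducible, it equals $V^\vee\otimes R$ for some $R$. The action of $G$ on $H_2(U,\C)/R$ then factors through the reductive group $\mathrm O(V)$. Hence there is a decomposition of $G$-modules
$$H_2(U,\C)/R=(W^\vee/R)\oplus V',\qquad V'\simeq V.$$
For a vanishing cycle $\delta$, the element $s_\delta$ sends $\delta$ to $-\delta$ and acts trivially on the first summand. So the image of $\delta$ lies in $V'$. Thus the image of $E$ lies in $V'$, and $\dim E\le b+\dim R$. Proposition \ref{span} now gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moving}]
By parallel transport, Proposition \ref{unipotent} holds for every base point. On the dual space $H$, the group $G_u$ consists of the maps $1+u$, where $u$ is any composite
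$$H\to W\to W/R^\perp\to V.$$
Since $F^2H$ maps onto $W$, it contains a complement $F'$ of $V$. This complement is the graph of a linear map $h\colon W'\to V$, and $(1+u)F'$ is the graph of $h+u|_{W'}$.

As $\dim W/R^\perp\ge b$, some $b$-dimensional subspace of $W'$ injects into $W/R^\perp$. On this subspace we can prescribe $u$ freely. So we can choose $u$ such that $h+u|_{W'}$ is surjective, and then $(1+u)F'+W'=H$. The condition $g(F^2H)+W'=H$ therefore defines a non-empty Zariski open subset of $G$. This subset meets the image of $\Pi$.
\end{proof}

\section{Proof of the main theorem}\label{main}
It remains to control the Picard group of the special fiber. Call $y\in T(\F_p)$ \emph{good} if $p$ is not an eigenvalue of the geometric Frobenius on $V\subset H^2(\overline X_y,\Q_2)$.

\begin{prop}\label{good}
We have
$$\liminf_{p\to\infty}\ p^{-8d}\,\#\{y\in T(\F_p)\mid y\text{ is good}\}\ge\frac12.$$
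\end{prop}

\begin{proof}
The spaces $V(1)$ form a lisse orthogonal $\Q_2$-sheaf on $T[1/2]$. Let $K$ be its monodromy group, and let $K_0\subset K$ be the image of $\pi_1(T_{\overline\Q})$. These are compact $2$-adic Lie groups, and $K_0$ is normal in $K$. By Proposition \ref{orthogonal}, the Lie algebra of $K_0$ is a non-zero ideal of the simple Lie algebra $\mathfrak{so}(V)$. So $K_0$ is open in $\mathrm O(V)(\Q_2)$ and has finite index in $K$.

Since $K_0$ contains a reflection, half of each coset of $K_0$ has determinant $1$. The number $b=(d-1)(d-2)^2$ is even, so $-1\in\mathrm{SO}(V)$. Hence $\det(1-g)$ does not vanish identically on the connected group $\mathrm{SO}(V)$, and its zero set there has Haar measure zero.

Fix $\varepsilon>0$ and a $K$-stable lattice. We can choose $n$ such that, in each coset of $K_0$, the elements with
\begin{equation}\label{noeigenvalue}
\det(1-g)\not\equiv0\pmod{2^n}
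\end{equation}
have proportion at least $\frac12-\varepsilon$. Let $\overline K$ and $\overline K_0$ be the images of $K$ and $K_0$ modulo $2^n$. Condition \eqref{noeigenvalue} depends only on the conjugacy class of $g$ in $\overline K$.

Consider the finite \'etale cover of $T[1/2]$ with group $\overline K$. For large $p$, its restriction to $T_{\F_p}$ has geometric monodromy group $\overline K_0$. By the Chebotarev theorem over finite fields, the Frobenius classes of the points of $T(\F_p)$ are equidistributed in one coset of $\overline K_0$, up to conjugacy, with relative error $O(p^{-1/2})$. The implied constant does not depend on $p$, because the Betti numbers of the fibers of a fixed cover are bounded. A point whose Frobenius satisfies \eqref{noeigenvalue} is good, and $\#T(\F_p)=p^{8d}(1+O(1/p))$. Letting $\varepsilon$ tend to zero proves the proposition.
\end{proof}

\begin{thm}\label{mainthm}
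For large $p$, let $\Omega_p$ be the set of transversal points of $T(\Z_p)$ whose image in $T(\F_p)$ is good. Then $\Omega_p$ is open in $\Z_p^{8d}$, and $\liminf_{p\to\infty}\mu(\Omega_p)\ge\frac12$. For $a\in\Omega_p$ and $X=X_a$, the group $\ch_0(X)$ is torsion-free, and
$$\im(\reg)=H^1_g(\Q_p,H^2(\overline X,\Q_p(2))).$$
\end{thm}

\begin{proof}
The assertions on $\Omega_p$ follow from Propositions \ref{almostall} and \ref{good}. Let $a\in\Omega_p$, and let $Y$ be the special fiber. Since the image of $a$ is good, the Frobenius invariants in $H^2(\overline Y,\Q_2(1))$ have dimension $\rho$. The lines are defined over $\Q_p$, so
$$\rho\le\rk\Pic(X)\le\rk\Pic(Y)\le\rho.$$
By Propositions \ref{image} and \ref{transrank}, the image of $\reg$ contains
\begin{equation}\label{final}
H^1(\Q_p,\Lambda(2))\oplus H^1_f(\Q_p,V(2)),
\end{equation}
which has dimension $2\rho+b-p_g=\rho+b_2-p_g$. By Proposition \ref{criterion}, the group $\ch_0(X)$ is torsion-free and the image of $\reg$ equals \eqref{final}.

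Finally, $V(2)^\vee(1)\simeq V(1)$. By \cite{KM}, the eigenvalue $p$ of $\varphi$ on $H^2_{\dR}(X)$ has multiplicity $\rho$, so $\Dc(V(1))^{\varphi=1}=0$. Then \eqref{BKformulas} gives $H^1_f(\Q_p,V(2))=H^1_g(\Q_p,V(2))$. Since also $H^1(\Q_p,\Lambda(2))=H^1_g(\Q_p,\Lambda(2))$, the space \eqref{final} is $H^1_g(\Q_p,H^2(\overline X,\Q_p(2)))$.
\end{proof}

\begin{rmk}\label{limits}
Over a finite extension $k$ of $\Q_p$, the space $H^1_f(k,V(2))$ has dimension $[k:\Q_p](b-p_g)$. The rank of $\partial$ is at most $(d-1)^2(d-2)$, because the symbols that span $E^\perp$ give Galois invariant classes. For $k\ne\Q_p$ the second number is smaller than the first. So the cycles supported on $D$ do not suffice over any larger field.
\end{rmk}

\end{document}
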